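\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1.3in,bottom=1.3in,left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{lllem}{Lopsided Local Lemma}
\newenvironment{proofclaim}{\noindent\emph{Proof.}}{\hfill$\Diamond$\vspace{1em}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dev}{\operatorname{dev}}

\title{Colouring Graphs with Large Cliques:\\Reed's Conjecture above Two Thirds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed conjectured that a graph of maximum degree $\Delta$ and clique number $\omega$ can be coloured with $\lceil \frac12(\Delta+1+\omega)\rceil$ colours. He proved this for large $\Delta$ when $\omega/\Delta$ is within about $10^{-8}$ of $1$. We prove the conjecture, with no error term, whenever $\omega\ge(\frac23+\varepsilon)\Delta$ and $\Delta$ is large in terms of $\varepsilon$. More precisely, writing $t=\Delta+1-\omega$, we show that the largest possible chromatic number in this range is $\frac12(\Delta+1+\omega)-\Theta(\sqrt{t\log t})$ as $t\to\infty$. The constant $\frac23$ in this formula is best possible.
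\end{abstract}

\section{Introduction}

The chromatic number of a graph $G$ lies between its clique number $\omega(G)$ and $\Delta(G)+1$, where $\Delta(G)$ is the maximum degree. A conjecture of Reed from 1998 places it in the lower half of this interval.

\begin{conjecture}\label{conj:reed}\emph{\cite{Reed}}
Every graph $G$ satisfies $\chi(G)\le\lceil\frac12(\Delta(G)+1+\omega(G))\rceil$.
\end{conjecture}

Reed verified this for graphs whose clique number is extremely close to their maximum degree. We quote his theorem in the form used in~\cite{BPP}.

\begin{theorem}\label{thm:reed}\emph{\cite{Reed}}
Conjecture~\ref{conj:reed} holds for every graph $G$ such that $\Delta(G)$ is sufficiently large and $\omega(G)\ge(1-\frac1{7\cdot10^7})\Delta(G)$.
\end{theorem}

He deduced that $\chi\le\lceil(1-a)(\Delta+1)+a\omega\rceil$ for some absolute constant $a>0$, and King and Reed~\cite{KingReed} later found a short proof. For large $\Delta$, the constant was raised to $1/26$ by Bonamy, Perrett and Postle~\cite{BPP}, to $1/13$ by Delcourt and Postle~\cite{DP}, and to $0.119$ by Hurley, de Joannis de Verclos and Kang~\cite{HJK}. These arguments show that a critical graph has sparse neighbourhoods and then colour it at random. Each step loses a constant factor, so they do not enlarge the range in which the conjecture itself is known.

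Conjecture~\ref{conj:reed} also holds when $\Delta$ is large and $\omega$ is at most a small power of $\Delta$~\cite{BKNP}. For $\omega$ linear in $\Delta$, we are not aware of a result for general graphs that goes substantially beyond Theorem~\ref{thm:reed}. The underlying extremal problem is the following.

\begin{question}\label{ques}
What is the largest chromatic number of a graph with maximum degree $\Delta$ and clique number $\omega$?
\end{question}

\subsection{Main Results}

Our first result extends Theorem~\ref{thm:reed} to the top third of the possible values of $\omega/\Delta$.

\begin{theorem}\label{thm:exact}
For every $\varepsilon>0$ there exists $\Delta_0$ such that every graph $G$ with $\Delta(G)\ge\Delta_0$ and $\omega(G)\ge(\frac23+\varepsilon)\Delta(G)$ satisfies $\chi(G)\le\lceil\frac12(\Delta(G)+1+\omega(G))\rceil$.
\end{theorem}

We derive it from a bound that is stronger than the conjecture.

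\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there exist $c>0$ and $t_0$ with the following property. Let $\Delta$ and $\omega$ be positive integers with $\omega\ge(\frac23+\varepsilon)\Delta$ and $t=\Delta+1-\omega\ge t_0$. If $\Delta(G)\le\Delta$ and $\omega(G)\le\omega$, then
$$\chi(G)\le\tfrac12(\Delta+1+\omega)-c\sqrt{t\log t}.$$
\end{theorem}

Theorem~\ref{thm:main} is sharp in two respects. First, $\frac23$ cannot be lowered. Replacing each vertex of a $5$-cycle by a clique of size $m$ gives a graph with $\Delta+1=3m$, $\omega=2m$ and $\chi=\lceil 5m/2\rceil$, see~\cite{Catlin}. Second, the saving has the right order, by a standard construction from Ramsey graphs.

\begin{proposition}\label{prop:lower}
There is a constant $c'$ such that, for all large $t$ and all $\Delta\ge2t$, some graph with maximum degree $\Delta$ and clique number $\omega=\Delta+1-t$ has chromatic number at least $\frac12(\Delta+1+\omega)-c'\sqrt{t\log t}$.
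\end{proposition}

Together these answer Question~\ref{ques} for $\omega\ge(\frac23+\varepsilon)\Delta$, up to the constant in the second-order term. For graphs on $\Delta+1$ vertices, the connection with Ramsey numbers is due to Gy\'arf\'as, Seb\H{o} and Trotignon~\cite{GST} and to Bir\'o, F\"uredi and Jahanbekam~\cite{BFJ}.

We do not prove Conjecture~\ref{conj:reed} in full. Our argument says nothing about small $\Delta$, and it uses $\omega>\frac23\Delta$ in several places. It does show that a counterexample of large maximum degree has $\omega<(\frac23+\varepsilon)\Delta$ and $\chi<(\frac56+\varepsilon)\Delta$. The second inequality is Theorem~\ref{thm:main} with $\omega=\lceil(\frac23+\varepsilon)\Delta\rceil$.

The proof sets aside a small proportion of the colours and colours as many vertices as possible with the others. An uncoloured vertex can trade places with any neighbour whose colour it sees only once. We choose the partial colouring at random, so that these trades are in equilibrium everywhere. The distribution is weighted so that uncoloured vertices accumulate only in the most constrained cliques. We then count the uncoloured vertices in each such clique with polylogarithmic error, and show that they have very few uncoloured neighbours elsewhere. Finally, we gain of order $\sqrt{\Delta\log\Delta}$ colours by recolouring a few further vertices, and finish greedily.

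Several ingredients are borrowed. Moving an uncoloured vertex is a classical device, used for instance by Mozhan~\cite{Mozhan}. The fact that private neighbours form a clique drives the proof of the fractional version of Conjecture~\ref{conj:reed}, see~\cite[Chapter 21]{MR}. Our treatment of intersecting cliques follows Hajnal~\cite{Hajnal} and Kostochka~\cite{Kostochka}. The concentration argument is a variant of Chatterjee's method of exchangeable pairs~\cite{Chatterjee}. The last reduction, through a theorem of King~\cite{King}, is the one used in~\cite{KingReed,BPP}.

\subsection{Outline of the Paper}

Section~\ref{sec:cliques} states the special case of Theorem~\ref{thm:main} that carries all the difficulty, and describes the large cliques. In Section~\ref{sec:balance} we choose the partial colouring. Section~\ref{sec:structure} determines where its uncoloured vertices lie, and Section~\ref{sec:finish} completes it. The results stated above are deduced in Section~\ref{sec:reed}.

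Graphs are finite and simple, and logarithms are natural.

\section{A Clique Lemma}\label{sec:cliques}

Sections~\ref{sec:cliques} to~\ref{sec:finish} prove the following statement.

\begin{theorem}\label{thm:tech}
For every $\varepsilon\in(0,\frac1{100}]$ there exists $c>0$ such that the following holds for all large $\Delta$. If $\omega=\lceil(\frac23+\varepsilon)\Delta\rceil$, $\Delta(G)\le\Delta$ and $\omega(G)\le\omega$, then $\chi(G)\le\frac12(\Delta+\omega)-c\sqrt{\Delta\log\Delta}$.
\end{theorem}

Fix such a graph $G$, with vertex set $V$. We choose constants
$$\varepsilon\gg\alpha\gg\eta\gg\theta\gg\rho\gg\kappa>0,$$
each sufficiently small in terms of the previous ones, and then take $\Delta$ large. Constants implicit in $O(\cdot)$ are absolute. The notation $o(\cdot)$ refers to $\Delta\to\infty$ with the constants above fixed. We also set
$$\xi=\Delta\log^5\Delta,\qquad \nu=\log^6\Delta,\qquad \beta=\kappa\sqrt{(\log\Delta)/\Delta}.$$

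A clique is \emph{big} if it has more than $\frac23(\Delta+1)$ vertices. If two big cliques $A$ and $B$ meet, then $|A\cup B|\le\Delta+1$, and so
\begin{equation}\label{eq:meet}
|B\setminus A|<\tfrac13(\Delta+1)<\tfrac12|B|.
\end{equation}
Hence two big cliques that both meet $B$ meet each other, and meeting is an equivalence relation on big cliques. A \emph{region} is the union of an equivalence class. Regions are pairwise disjoint, and a big clique that meets a region is contained in it.

A clique is \emph{near-maximum} if it has at least $\omega-\eta^2\Delta$ vertices. Such a clique is big.

\begin{lemma}\label{lem:core}
Let $R$ be a region containing a near-maximum clique. There is a subset $C$ of a near-maximum clique of $R$ such that $|C|\ge(\frac13+\varepsilon)\Delta$, and $|C\setminus A|\le\eta\Delta$ for every near-maximum clique $A\subseteq R$.
\end{lemma}

\begin{proof}
Start with $C=W=A_1$, where $A_1\subseteq R$ is near-maximum. As long as some near-maximum $A\subseteq R$ has $|C\setminus A|>\eta\Delta$, replace $C$ by $C\cap A$ and $W$ by $W\cup A$. There are at most $1/\eta$ steps. Before each step, $C\cup(A\cap W)$ is a clique, so
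$$|C\cap A|+|W\cup A|\ge|C|+|W|+|A|-\omega\ge|C|+|W|-\eta^2\Delta.$$
Thus $|C|+|W|\ge2\omega-2\eta\Delta$ throughout. While $C$ is nonempty we have $|W|\le\Delta+1$, and hence $|C|\ge(\frac13+\varepsilon)\Delta$. By~\eqref{eq:meet} with $B=A_1$, the set $C$ is then still nonempty after the next step.
\end{proof}

We fix one such set in each region that contains a near-maximum clique, and call it the \emph{core} of the region.

\section{A Balance Lemma}\label{sec:balance}

\subsection{Holes and Swaps}

Let $k_0=\lfloor\frac12(\Delta+\omega)-\theta\Delta\rfloor$. Until Section~\ref{sec:finish}, a colour is an element of $\{1,\dots,k_0\}$. A proper partial colouring $\phi$ of $G$ is \emph{optimal} if it colours as many vertices as possible.

Let $\phi$ be optimal. Its uncoloured vertices are called \emph{holes}, and $U$ is the set of holes. We write $n(v,c)$ for the number of neighbours of $v$ with colour $c$. For a coloured vertex $x$, let
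$$P_x=\{v\in N(x): n(v,\phi(x))=1\},$$
and let $P_x=\emptyset$ if $x$ is a hole. If $u\in U\cap P_x$, then the \emph{swap} $(u,x)$ gives $u$ the colour of $x$ and uncolours $x$. The new colouring is optimal, and the swap $(x,u)$ leads back to $\phi$.

Let $d^+(u)$ be the number of swaps available to the hole $u$. Every colour appears on $N(u)$, and $d^+(u)$ colours appear exactly once. Therefore
\begin{equation}\label{eq:out}
d^+(u)\ge2k_0-|N(u)\setminus U|\ge\omega-3\theta\Delta.
\end{equation}

The \emph{rate} of a hole $u$, and of each swap $(u,x)$, is
$$r(u)=\begin{cases}\min\{1,\rho|C|/|U\cap C|\}&\text{if $u$ lies in a core $C$,}\\ 1&\text{otherwise.}\end{cases}$$
For $A\subseteq V$, let $r(A)$ be the sum of the rates of the holes in $A$. Thus $r(C)\le\rho|C|$ for every core $C$, however many holes it contains. The \emph{load} of a vertex $x$ is $\lambda(x)=r(P_x)$. We write $\lambda(A)=\sum_{x\in A}\lambda(x)$ and $H=\max_x\lambda(x)$. The \emph{flow} from $A$ to $B$ is $\Phi(A,B)=\sum_{x\in B}r(A\cap P_x)$. In particular, $\Phi(V,A)=\lambda(A)$.

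A vertex is \emph{loose} if it is a hole or has load greater than $1$.

\begin{proposition}\label{prop:loose}
If $y,y'\in P_x$ are distinct, loose and non-adjacent, then both are coloured and $\phi(y)=\phi(y')$.
\end{proposition}

\begin{proof}
Suppose not. A loose coloured vertex can be swapped with at least two holes. So we can make both $y$ and $y'$ holes by at most two swaps, which use different holes and different colours. Neither swap uses $\phi(x)$. Now uncolour $x$ and give its colour to $y$ and $y'$. This contradicts optimality.
\end{proof}

Let $K_x$ consist of the holes in $P_x$ and, for each colour appearing on a loose vertex of $P_x$, one such vertex of maximum load. By Proposition~\ref{prop:loose}, $K_x\cup\{x\}$ is a clique.

\begin{proposition}\label{prop:lip}
Let $M(u,x)$ be the rate of the swap $(u,x)$, or $0$ if that swap is not available. One swap changes the matrix $M$ by at most $8\Delta$ in the entrywise $\ell_1$ norm.
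\end{proposition}

\begin{proof}
The rows of the two swapped vertices contribute at most $2\Delta$. Each of their at most $2\Delta$ neighbours gains at most one swap and loses at most one. Finally, at most two cores gain or lose a hole. In each, the rates of the other holes change by at most $1$ in total, which contributes at most $\Delta$.
\end{proof}

\subsection{Choosing the Colouring}

A \emph{test set} is a set of the form $B\cap B'$ or $B\setminus B'$. Here $B$ is a neighbourhood $N(y)$, a set $P_y$ or a core, and $B'$ is a set of one of these kinds or a region. For adjacent vertices $v$ and $v'$, a colour $c$ is \emph{plain} if $n(v,c)=n(v',c)\le2$. Let $Y(v,v')$ be the number of colours that are not plain.

\begin{lemma}\label{lem:balance}
There is an optimal colouring $\phi$ with the following properties.
\begin{enumerate}[(a)]
\item Every test set $A$ satisfies $\Phi(A,V\setminus A)\le(1+1/\log\Delta)\,\Phi(V\setminus A,A)+\xi$.
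\item If $y$ and $z$ are adjacent and coloured, then the vertices of $P_y\setminus P_z$ that do not have colour $\phi(z)$ have total load at most $2\Delta\, r(P_y\setminus P_z)+\xi$.
\item Every vertex $y$ satisfies $\lambda(P_y\setminus K_y)\le\xi$.
\item If $v$ and $v'$ are adjacent, then the swaps $(u,x)$ with $u\in N(v)\setminus N(v')$, $x\notin N(v)$ and $\phi(x)$ plain have total rate at most $4H\,Y(v,v')+\xi$.
\end{enumerate}
\end{lemma}

We choose $\phi$ among all optimal colourings with probability proportional to
$$w(U)=\prod_{\text{cores }C}\ \prod_{i=1}^{|U\cap C|}\max\Big\{1,\frac{i}{\rho|C|}\Big\}.$$
Note that $w(U)r(u)=w(U\setminus\{u\})$ for every hole $u$. Hence, if a swap $e$ leads from $\phi$ to $\phi'$ and $\bar e$ is its reverse, then
\begin{equation}\label{eq:rev}
\PP[\phi]\,r(e)=\PP[\phi']\,r(\bar e).
\end{equation}
This identity yields the following inequality, which is proved in Section~\ref{sec:conc}.

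\begin{lemma}\label{lem:conc}
Let $\Omega$ be a nonempty set of optimal colourings and $\mathcal M$ a set of swaps between members of $\Omega$. Let $f,g:\Omega\to[0,\infty)$ change by at most $20\Delta$ along each swap in $\mathcal M$. Suppose that, at each $\phi\in\Omega$, the available swaps in $\mathcal M$ have total rate at least $f(\phi)$, and the available reverses of swaps in $\mathcal M$ have total rate at most $g(\phi)$. Then
$$\PP\big[f>(1+1/\log\Delta)g+\Delta\log^4\Delta\ \big|\ \phi\in\Omega\big]\le e^{-\log^2\Delta}.$$
\end{lemma}

We also need the local lemma in the form given by Erd\H{o}s and Spencer~\cite{ES}.

\begin{lllem}
Let $\mathcal B$ be a finite family of events, and let $d\ge1$. Suppose that each $B\in\mathcal B$ has a set $\mathrm{Dep}(B)\subseteq\mathcal B$ of at most $d$ events such that $B$ has probability at most $p$ conditional on the non-occurrence of any family of events outside $\mathrm{Dep}(B)$. If $4pd\le1$, then with positive probability no event in $\mathcal B$ occurs.
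\end{lllem}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We introduce a bad event for the failure of each instance of (a)--(d), and give it a \emph{centre}. In (a) this is a vertex $y$ with $B\subseteq N[y]$, and we need only consider sets $B'$ that can meet $N[y]$. In (b) and (c) the centre is $y$, and in (d) it is $v$. Each vertex is the centre of $\Delta^{O(1)}$ events, and each event is determined by the restriction of $\phi$ to the ball of radius $5$ about its centre.

It suffices to show that each event has probability at most $e^{-\log^2\Delta}$ conditional on any colouring outside its ball. Indeed, the local lemma then applies with $d=\Delta^{O(1)}$, two events being dependent when their balls meet. So fix an event and condition on $\phi$ outside its ball. All swaps considered below take place inside the ball.

\medskip
\emph{Properties (a) and (b).} Let $A$ be the test set, with $A=P_y\setminus P_z$ in (b). For each of the at most two sets $P_x$ in the definition of $A$, condition further on whether $x$ is coloured and, if so, on its colour and its entire colour class. Now $A$ is fixed. Let $\mathcal M$ consist of the swaps $(u,x)$ with $u\in A$ and $x\notin A$ that do not use a fixed colour class. Let $f$ and $g$ be the total rates of these swaps and of their reverses. By Proposition~\ref{prop:lip}, Lemma~\ref{lem:conc} applies. It gives (a), since $\Phi(A,V\setminus A)\le f+2|A|$ and $g\le\Phi(V\setminus A,A)$.

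For (b), exchange the roles of $f$ and $g$. With the required probability, the load in question is at most
$$\Phi(A,A)+g\le\Phi(A,A)+2f+\xi\le2\Delta\,r(A)+\xi.$$

\medskip
\emph{Property (c).} We may assume that $y$ is coloured. Condition on its colour and its colour class, which fixes $P_y$. For each colour, take the numbers $\max\{\lambda(x)-1,0\}$ over the vertices $x\in P_y$ of that colour and discard a largest one. Let $f$ be the sum of all the remaining numbers. Then $\lambda(P_y\setminus K_y)\le f+\Delta$, and $f$ changes by at most $8\Delta$ under a swap.

Let $\mathcal M$ consist of the swaps $(u,x)$ such that $x\in P_y$ and some other loose vertex $x'\in P_y$ has the same colour as $x$. Their total rate is at least $f$. By Proposition~\ref{prop:loose}, $x'$ is adjacent to every hole in $P_y$. So after the swap, $x$ is the only hole in $P_y$ not adjacent to $x'$, and the reverse swap is the one that gives this hole the colour of $x'$. It is therefore determined by $x'$. Hence at most $\Delta$ reverse swaps are available at any colouring, and Lemma~\ref{lem:conc} with $g=\Delta$ gives (c).

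\medskip
\emph{Property (d).} Let $\mathcal M$ consist of the swaps in the statement, and let $f$ be their total rate. After such a swap in colour $c$, we have $n(v',c)<n(v,c)\le3$. So we may let $g$ be the total load of those neighbours of $v$ whose colour is not plain and appears at most three times on $N(v)$. Under a swap in colour $c$, the terms of $f$ or $g$ in other colours change by at most $8\Delta$ in total. The terms in colour $c$ never sum to more than $3\Delta$. Thus Lemma~\ref{lem:conc} applies, and (d) follows from $g\le3H\,Y(v,v')$.
\end{proof}

\subsection{Concentration Details}\label{sec:conc}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Work conditionally on $\phi\in\Omega$, which preserves~\eqref{eq:rev}. Let $\delta=1/\log\Delta$, $F=f-(1+\delta)g$ and $\tau=\log(1+\delta)/(100\Delta)$. Along a swap in $\mathcal M$, the quantity $e^{\tau F}$ changes by a factor of at most $1+\delta$. Summing over the swaps $e\in\mathcal M$, with $e$ leading from $\phi$ to $\phi'$, we get
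$$\E[fe^{\tau F}]\le\sum_e\PP[\phi]r(e)e^{\tau F(\phi)}\le(1+\delta)\sum_e\PP[\phi']r(\bar e)e^{\tau F(\phi')}\le(1+\delta)\E[ge^{\tau F}].$$
Thus $\E[Fe^{\tau F}]\le0$. Since $xe^{\tau x}\ge-1/\tau$ for all real $x$, it follows that $\PP[F\ge a]\le e^{-\tau a}/(\tau a)$ for all $a>0$. For $a=\Delta\log^4\Delta$ we have $\tau a\ge\frac1{200}\log^3\Delta$, which gives the result.
\end{proof}

\section{A Structure Lemma}\label{sec:structure}

From now on $\phi$ is a fixed colouring as in Lemma~\ref{lem:balance}. By~\eqref{eq:out} and Lemma~\ref{lem:balance}(a), every test set $A$ satisfies
\begin{equation}\label{eq:bal}
(\omega-3\theta\Delta)\,r(A)\le\Phi(A,V)\le(1+o(1))\lambda(A)+\xi.
\end{equation}
If in addition $A\subseteq P_x$, then Lemma~\ref{lem:balance}(c) gives
\begin{equation}\label{eq:balK}
(\omega-3\theta\Delta)\,r(A)\le(1+o(1))\lambda(A\cap K_x)+3\xi.
\end{equation}

\subsection{Crowded Cores}

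We first show that the bound $r(C)\le\rho|C|$ on the cores controls every load in the graph.

\begin{lemma}\label{lem:level}
We have $H\le(1+O(\eta))\rho\omega$. Consequently, every test set $A$ satisfies $r(A)\le(1+O(\eta))\rho|A|+\nu$.
\end{lemma}

\begin{proof}
Let $\lambda(x)=H$. We may assume that $H\ge\rho\omega$, so that $\xi=o(H\Delta)$. By~\eqref{eq:balK} with $A=P_x$, we have $|K_x|\ge\omega-4\theta\Delta$. So $K_x$ is near-maximum. The core $C$ of its region satisfies $|K_x\setminus C|\le\omega-|C|+\eta\Delta$. Applying~\eqref{eq:balK} to $P_x\setminus C$ gives
$$H\le r(C)+r(P_x\setminus C)\le\rho|C|+\big(1-|C|/\omega+O(\eta)\big)H.$$
As $|C|\ge\Delta/3$, the first statement follows. The second then follows from~\eqref{eq:bal}.
\end{proof}

A core $C$ is \emph{crowded} if it contains more than $\rho|C|$ holes, in which case $r(C)=\rho|C|$. Holes outside crowded cores have rate $1$.

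For the rest of this section, let $C$ be a crowded core and $R$ its region. Fix a vertex $s\in R$ whose load is largest in $R$, and write
$$L=\lambda(s),\qquad K=K_s,\qquad K^*=K\setminus U,\qquad h=|K\cap U|.$$
We call $K$ a \emph{crowded clique}. The holes of $K$ are exactly those of $P_s$, so $\pi(A)=r(A\cap K)/L$ defines a probability distribution on them. A vertex $x\in R$ is \emph{full} if $\lambda(x)\ge(1-\eta^4)L$.

\begin{lemma}\label{lem:closed}
We have $L=(1\pm O(\eta))\rho\omega$ and $|K^*|\ge\omega-4\theta\Delta$. Every full vertex $x$ satisfies $K_x\subseteq R$ and $|K_x\cap K|\ge\omega-O(\eta)\Delta$.
\end{lemma}

\begin{proof}
By~\eqref{eq:bal} with $A=C$, we have $L\ge(1-O(\theta))\rho\omega$. Lemma~\ref{lem:level} gives the upper bound on $L$.

Call $x\in R$ \emph{high} if $\lambda(x)\ge(1-\eta^2/2)L$. For such a vertex, \eqref{eq:balK} gives
\begin{equation}\label{eq:high}
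\lambda(K_x)\ge(\omega-4\theta\Delta)\lambda(x).
\end{equation}
Since $H\le(1+O(\eta))L$, the clique $K_x\cup\{x\}$ is big, and so it lies in $R$. Thus all loads in $K_x$ are at most $L$, and~\eqref{eq:high} shows that $K_x$ is near-maximum. For $x=s$ it shows that $|K^*|\ge\omega-4\theta\Delta$.

Next we count the high vertices. If $x$ is high, then $|C\setminus P_x|\le\eta\Delta$ by Lemma~\ref{lem:core}. So $r(C\cap P_x)\ge(1-O(\eta))\rho|C|$ by Lemma~\ref{lem:level}. On the other hand, \eqref{eq:bal} gives
$$\sum_x r(C\cap P_x)=\Phi(C,V)\le(1+O(\eta))\rho\omega|C|.$$
Hence there are at most $\omega+O(\eta)\Delta$ high vertices.

If $x$ is full, then~\eqref{eq:high} gives $\sum_{y\in K_x}(1-\lambda(y)/L)\le2\eta^4\Delta$. So $K_x$ contains at least $\omega-5\eta^2\Delta$ high vertices. The same is true of $K$, and the last statement follows.
\end{proof}

In particular $K\subseteq R$, so the crowded cliques of different cores are disjoint. Applying~\eqref{eq:balK} to $P_s\cap N(y)$, we obtain for every vertex $y$
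\begin{equation}\label{eq:unif}
\pi(N(y))\le|N(y)\cap K|/\omega+O(\theta).
\end{equation}

A vertex is \emph{attached} to $K$ if it has at least $\omega-2\alpha\Delta$ neighbours in $K$. The vertices of $K$ are attached, and so are those of $K_x$ for every full $x$. If $y$ is attached, then $y\in P_z$ for every neighbour $z\in K^*$ whose colour does not appear on $N(y)\setminus K$. Therefore
\begin{equation}\label{eq:att}
|\{z\in K^*:y\in P_z\}|\ge2(\omega-2\alpha\Delta)-\Delta-4\theta\Delta\ge\tfrac12\omega+\varepsilon\Delta.
\end{equation}
So any two attached vertices lie together in $P_z$ for at least $2\varepsilon\Delta$ vertices $z\in K^*$.

\subsection{Counting the Holes}

Define the \emph{slack} of $K$ by
$$\sigma=\tfrac12(\Delta+1+\omega)-k_0-h+\nu,$$
and note that $\sigma\le2\theta\Delta$. Let $b(c)=1$ if the colour $c$ appears on $K$, and $b(c)=2$ otherwise. For a hole $u\in K$, let $\dev(u)=\sum_c|n(u,c)-b(c)|$.

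The next lemma is the main step. It shows that the slack is positive, and that it bounds every departure from the ideal situation in which each hole of $K$ sees each colour $c$ exactly $b(c)$ times.

\begin{lemma}\label{lem:slack}
We have $\sigma\ge\nu/3$. Moreover, each of the following is $O(\eta^{-4})\sigma$:
\begin{enumerate}[(a)]
\item $\omega-|K|$, and the number of vertices of $K^*$ that are not full;
\item $\Phi(V\setminus P_s,P_s)/L$;
\item $\E_\pi[\dev(u)]$, and hence also $\sum_{x\in K^*}(1-\pi(P_x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
$$D=\omega-|K|+\sum_{x\in K^*}\Big(1-\frac{\lambda(x)}L\Big)+\nu.$$
The quantities in (a) are at most $\eta^{-4}D$. Note also that $\xi=o(DL)$.

\begin{claim}\label{cl:inflow}
We have $\Phi(V\setminus P_s,P_s)=O(\eta^{-4})DL$.
\end{claim}

\begin{proofclaim}
Let $x\in K^*$ be full. Suppose that $y\in K_x\setminus P_s$ and $y'\in K$ are non-adjacent. Both are loose and attached, so they have the same colour by~\eqref{eq:att} and Proposition~\ref{prop:loose}. Then $P_{y'}$ contains no neighbour of $y$, and so $y'$ is not full by Lemma~\ref{lem:closed}.

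Thus $K_x\setminus P_s$ forms a clique with the holes and the full vertices of $K$. It follows that $|K_x\setminus P_s|\le2\eta^{-4}D$. By~\eqref{eq:balK}, we get $r(P_x\setminus P_s)=O(\eta^{-4})DL/\Delta$.

Now sum $r(P_x\setminus P_s)$ over $x\in P_s$. The full vertices of $K^*$ contribute $O(\eta^{-4})DL$. The other vertices of $K^*$ contribute at most $L$ each, and $P_s\setminus K$ contributes at most $\xi$.
\end{proofclaim}

By Claim~\ref{cl:inflow} and Lemma~\ref{lem:balance}(a), the flow out of $P_s$ exceeds the flow into $P_s$ by at most $o(DL)$. Therefore
$$\E_\pi[d^+(u)]=\frac{\Phi(P_s,V)}L\le\frac{\lambda(K)}L+o(D)=\omega-h+\nu-(1-o(1))D.$$
Each hole of $K$ is adjacent to $h-1$ other holes, so $d^+(u)\ge2k_0-\Delta+h-1$ by~\eqref{eq:out}. Comparing the two bounds gives $(1-o(1))D\le2\sigma$. Hence $\nu\le D\le3\sigma$, which proves everything except (c).

For a hole $u\in K$ we have
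$$\sum_c(n(u,c)-b(c))\le(\Delta-h+1)-(2k_0-|K^*|)\le2\sigma.$$
A negative term of this sum equals $-1$ and corresponds to a swap $(u,x)$ with $x\notin K$. The expected number of such swaps is at most $(\Phi(P_s,V\setminus P_s)+\xi)/L=O(\eta^{-4})\sigma$. This bounds $\E_\pi[\dev(u)]$. Finally, if $x\in K^*$ and $u\notin P_x$, then the colour $\phi(x)$ contributes at least $1$ to $\dev(u)$.
\end{proof}

We now show that the holes of $K$ have few uncoloured neighbours outside $K$. The reason is that such neighbours would keep changing the colours seen by some holes of $K$ and not by others.

\begin{lemma}\label{lem:isolated}
Every hole of $\phi$ has rate at least $\rho/(3\theta)$. Moreover,
\begin{enumerate}[(a)]
\item $\sum_{u\in U\setminus K}\pi(N(u))\le\sqrt\theta\,\sigma$;
\item every hole in $K\cup C$ has at most $(1-\varepsilon)\theta\Delta$ neighbours in $U\setminus K$.
\end{enumerate}
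\end{lemma}

\begin{proof}
Let $X$ be the set of holes outside $K$ with at least $\Delta/3$ neighbours in $K$. A hole in $X$ sees every colour and has at most $2\Delta/3$ neighbours outside $K$. So it lies in $P_z$ for at least $|K^*|-2\Delta/3\ge\varepsilon\Delta/2$ vertices $z\in K^*$. By Lemma~\ref{lem:slack}(b),
\begin{equation}\label{eq:stray}
r(X)=O(\eta^{-5})\rho\sigma.
\end{equation}
By Lemma~\ref{lem:core}, $X$ contains all holes of $C\setminus K$. Hence $r(C\cap K)\ge(1-\eta)\rho|C|$. The holes of $C$ have equal rates, and $h\le(1+o(1))\theta\Delta$ because $\sigma>0$. Since $|C|\ge(\frac13+\varepsilon)\Delta$, this common rate is at least $\rho/(3\theta)$. This holds for every crowded core, which proves the first statement.

Let $W=U\setminus(K\cup X)$.

\begin{claim}\label{cl:mobile}
For all holes $v,v'\in K$ we have
$$r\big((W\cap N(v))\setminus N(v')\big)=O(\rho/\varepsilon)\big(\dev(v)+\dev(v')+\nu\big).$$
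\end{claim}

\begin{proofclaim}
We may assume that $v\ne v'$. Let $Y=Y(v,v')$, so that $Y\le\dev(v)+\dev(v')$. If $Y>\varepsilon\Delta/2$, then the claim follows from $r(N(v))\le2\rho\Delta$.

Otherwise, let $u$ be a hole in the set under consideration. Among its swaps $(u,x)$, fewer than $\Delta/3$ have $x\in K$, at most $\Delta-|K|+1$ have $x\in N(v)\setminus K$, and at most $Y$ use a colour that is not plain. By~\eqref{eq:out}, at least $2\omega-\frac43\Delta-O(\theta)\Delta-Y\ge\varepsilon\Delta$ swaps remain. All of them are counted in Lemma~\ref{lem:balance}(d), so the left-hand side is at most $(4HY+\xi)/(\varepsilon\Delta)$.
\end{proofclaim}

By~\eqref{eq:unif}, each $u\in W$ has $\pi(N(u))\le\frac12$. Choose $v$ and $v'$ independently from $\pi$ in Claim~\ref{cl:mobile}, and apply Lemma~\ref{lem:slack}(c). This gives
$$\sum_{u\in W}r(u)\pi(N(u))=O(\eta^{-5})\rho\sigma.$$
Adding~\eqref{eq:stray} and using $r(u)\ge\rho/(3\theta)$, we see that the sum in (a) is $O(\eta^{-5})\theta\sigma\le\sqrt\theta\,\sigma$.

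A hole $u\in K\cup C$ lies in a near-maximum clique of $R$, so $|N(u)\setminus R|\le(\frac13-\varepsilon+\eta)\Delta$. By Lemma~\ref{lem:level} and the bound on the rates, $N(u)\setminus R$ contains at most $(1-2\varepsilon)\theta\Delta$ holes. The holes in $R\setminus C$ have rate $1$, so at most $2\rho\Delta$ of them are adjacent to $u$. Finally, $C\setminus K$ contains $O(\eta^{-5})\theta^2\Delta$ holes by~\eqref{eq:stray}. This proves (b).
\end{proof}

\subsection{Cliques with Little Slack}

Say that $K$ is \emph{tight} if $\sigma\le4\beta\Delta$. A vertex $x\in K^*$ is \emph{good} if $\pi(P_x)\ge\frac12$. Let
$$J=\{y\in V\setminus(K\cup U):\pi(N(y))\ge1-\alpha\}.$$
By~\eqref{eq:unif}, every vertex of $J$ is attached to $K$. A \emph{couple} is a pair of vertices of $J$ that share a colour appearing nowhere else on $K\cup J$. We bound the number of couples using a theorem of Ajtai, Koml\'os and Szemer\'edi.

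\begin{theorem}\label{thm:AKS}\emph{\cite{AKS}}
There exists $c_0>0$ such that every graph on $n$ vertices with no independent set of size three has a clique of size at least $c_0\sqrt{n\log n}$.
\end{theorem}

\begin{lemma}\label{lem:couples}
If $K$ is tight, then there are at most $\alpha\Delta$ couples.
\end{lemma}

\begin{proof}
Let $K_0$ consist of those holes and good vertices of $K$ that lie in $P_z$ for all but at most $\varepsilon\Delta$ vertices $z\in K^*$. Let $q=\omega-|K_0|$.

\begin{claim}\label{cl:K0}
We have $q\le\sqrt{\kappa\Delta\log\Delta}$.
\end{claim}

\begin{proofclaim}
For $z\in K^*$, Lemma~\ref{lem:balance}(b) with $y=s$ shows that $K^*\setminus P_z$ contains at most $3\Delta(1-\pi(P_z))+\nu$ full vertices. Every hole of $K$ has $\pi$-measure at least $1/(3\theta\Delta)$, so $K\setminus P_z$ contains at most $\Delta(1-\pi(P_z))$ holes. Summing over $z$ and using Lemma~\ref{lem:slack}(c), we find that $O(\eta^{-5})\sigma$ holes and full vertices of $K$ lie outside more than $\varepsilon\Delta$ of the sets $P_z$. Lemma~\ref{lem:slack} also bounds $\omega-|K|$ and the number of vertices of $K^*$ that are not full or not good. Hence $q=O(\eta^{-5})\sigma=O(\eta^{-5})\kappa\sqrt{\Delta\log\Delta}$.
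\end{proofclaim}

A couple is \emph{good} if, for a set of holes of $\pi$-measure at least $\frac12$, its two vertices are the only neighbours with their colour. By Lemma~\ref{lem:slack}(c) and the definition of $J$, all but $o(\Delta)$ couples are good. A \emph{unit} is a good couple or a single vertex of $K_0$. Distinct coloured units have distinct colours. If a coloured unit is uncoloured, then at least $L/2$ holes can take its colour.

\begin{claim}\label{cl:exchange}
Let $j=o(\Delta)$. The union of $j$ units cannot be partitioned into $j-1$ independent sets so that each part $I$ with $|I|\ge2$ lies in a set $P_{z(I)}$, where the vertices $z(I)\in K^*$ are distinct.
\end{claim}

\begin{proofclaim}
Suppose it can. Regard each $z(I)$ not already among the units as an extra unit and an extra part, increasing $j$ accordingly. Suppose that $i$ of the units are holes. Uncolour the other units, which releases $j-i$ colours. Give the colour of $z(I)$ to $I$, for each part $I$ with $|I|\ge2$. Give the remaining released colours to distinct holes that lie outside the units and can take them.

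The colouring is proper. Each released colour has been given to one part or one hole, and the uncoloured parts are single vertices. So the number of holes is now $|U|-i+(j-1)-(j-i)=|U|-1$, a contradiction.
\end{proofclaim}

By~\eqref{eq:att}, there are at least $\varepsilon\Delta$ choices for $z(I)$ if $I$ consists of two attached vertices and at most one further vertex from $K_0$. So the condition in Claim~\ref{cl:exchange} can always be met for such parts.

Each good couple $\{y,y'\}$ has a member adjacent to all of $K_0$. Otherwise, let $x,x'\in K_0$ be non-adjacent to $y,y'$ respectively. If $x\ne x'$, then the parts $\{x,y\}$ and $\{x',y'\}$ contradict Claim~\ref{cl:exchange}. If $x=x'$, then the part $\{x,y,y'\}$ does. Let $T$ contain one such member from each good couple. Then $\omega(G[T])\le q$.

Suppose that the lemma fails, so that $|T|\ge\alpha\Delta/2$. By~\eqref{eq:att}, at least a third of the vertices $z\in K^*$ satisfy $|P_z\cap T|\ge|T|/4$. By Theorem~\ref{thm:AKS} and Claim~\ref{cl:K0}, every set of $\alpha\Delta/10$ vertices of $T$ contains an independent triple. So we can greedily choose $q+1$ disjoint independent triples in $T$, each inside $P_z$ for a different $z\in K^*$.

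Let $T'$ be the set of the $3q+3$ partners of their vertices. Then $|K_0\cup T'|=\omega+2q+3$, so $K_0\cup T'$ contains $q+2$ disjoint non-adjacent pairs. Take as units the $3q+3$ couples involved and the vertices of $K_0$ in these pairs. Take as parts the $q+1$ triples, the $q+2$ pairs, and the remaining vertices of $T'$ as singletons. There is one part fewer than there are units, which contradicts Claim~\ref{cl:exchange}.
\end{proof}

\section{Completing the Colouring}\label{sec:finish}

We now consider all crowded cliques at once, and write $\pi_K$, $\sigma_K$ and $J_K$ for the objects associated with $K$. No vertex is attached to two crowded cliques, so the sets $K\cup J_K$ are pairwise disjoint. By Lemmas~\ref{lem:level} and~\ref{lem:closed}, applied with the test sets $N(y)$ and $N(y)\setminus P_s$, we have
\begin{align}
\sum_{K}\pi_K(N(y))&\le2&&\text{for all }y\in V,\label{eq:sumall}\\
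\sum_{K'\ne K}\pi_{K'}(N(y))&\le(1+O(\eta))\frac{\Delta-\omega+2\alpha\Delta}\omega\le\frac12-\varepsilon&&\text{for all }y\in K\cup J_K.\label{eq:sumatt}
\end{align}

\subsection{Gaining Colours}

The next step uncolours a sparse set of vertices, which we call \emph{evicted}, so that some holes can take their colours. The evicted vertices will receive new colours. Such a colour may be lost to $K$ if it is used on $K\cup J_K$, and the lemma accounts for this cost.

\begin{lemma}\label{lem:evict}
We can evict a set of vertices, partition it into independent \emph{groups} of size one or two, and then properly colour some holes of crowded cliques with colours from $\{1,\dots,k_0\}$, so that the following hold.
\begin{enumerate}[(a)]
\item Every vertex has at most $4\beta\Delta$ evicted neighbours, and each group of size two lies in some set $K\cup J_K$.
\item In each crowded clique $K$, the number $a_K$ of newly coloured holes is $o(\Delta)$, and their colours do not appear on $K$ under $\phi$.
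\item If $e_K$ good vertices of $K$ are evicted and $z_K$ groups lie in $K\cup J_K$, then
$$a_K+e_K-z_K+\sigma_K/2\ge\varepsilon\beta\Delta/20.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For each crowded clique $K$, let $B_K$ consist of $J_K$ and the vertices of $K^*$ that are not good. Since $\sum_y\pi_K(N(y))\le\Delta$, we have $|B_K|\le\Delta/(1-\alpha)$.

Suppose that $K$ is tight. For $i\in\{0,1\}$, let $n_i$ be the number of colours that are absent from $K$ and appear exactly $i$ times on $J_K$. Let $J^1_K$ be the set of the $n_1$ vertices of $J_K$ with colours of the second kind. Consider a colour that appears $j$ times on $J_K$, where either $j\ge3$ or the colour also appears on $K$. It contributes at least $j/4$ to $\E_\pi[\dev(u)]$, which is $o(\Delta)$. Together with Lemmas~\ref{lem:slack} and~\ref{lem:couples}, this gives
\begin{equation}\label{eq:n01}
|B_K|\le n_1+3\alpha\Delta\qquad\text{and}\qquad n_0+n_1\ge k_0-\omega-2\alpha\Delta\ge\Delta/7.
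\end{equation}
Let $M_K$ be a maximal set of disjoint non-adjacent pairs among $J_K^1$ and the good vertices of $K$. The unpaired vertices form a clique, so $|M_K|\ge n_1/2-3\theta\Delta$.

We give $K$ a list of \emph{plans}. There is one plan for each of the $n_0$ colours absent from $K\cup J_K$, and it \emph{owns} that colour. There is one plan for each pair in $M_K$, and it owns the colours of the one or two vertices of the pair that lie in $J^1_K$. No colour is owned by two plans of $K$. Cliques that are not tight have no plans.

Activate each plan independently with probability $\beta$. For each colour $c$ owned by an active plan of $K$, choose a hole $u$ independently from $\pi_K$, and call $(u,c)$ a \emph{request}. An active plan is \emph{executed} if each of its requests has $n(u,c)\le2$. In that case we evict the neighbours of $u$ with colour $c$, for each of its requests. We also evict the pair of the plan, if it has one, and make that pair a group. All other evicted vertices are groups of size one.

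Order the requests of each clique. A request $(u,c)$ \emph{clashes} if $u$ occurs in an earlier request of the same clique, or if another clique has a request $(u',c)$ with $u'\in N(u)$. For each request $(u,c)$ of an executed plan that does not clash, give $u$ the colour $c$. The resulting colouring is proper.

\begin{claim}\label{cl:random}
With positive probability, the following hold for every vertex $y$ and every crowded clique $K$.
\begin{enumerate}[(i)]
\item At most $4\beta\Delta$ neighbours of $y$ are evicted, and at most $3\beta\Delta$ requests have their hole in $N[y]$.
\item Plans of other cliques evict at most $\beta(\frac12-\varepsilon)|B_K|+o(\beta\Delta)$ vertices of $B_K$.
\item If $K$ is tight, then at least $\beta(n_0+|M_K|)-o(\beta\Delta)$ of its plans are executed.
\item At most $\Delta^{1/3}$ requests of $K$ clash.
\end{enumerate}
\end{claim}

\begin{proofclaim}
A vertex $x$ is evicted through a request of $K'$ with probability at most $\beta\pi_{K'}(N(x))$. It is evicted as a member of a pair with probability at most $\beta$, and only by the clique to which it is attached. By~\eqref{eq:sumall}, the two quantities in (i) have expectations at most $3\beta\Delta$ and $2\beta\Delta$. By~\eqref{eq:sumatt}, the expectation in (ii) is at most $\beta(\frac12-\varepsilon)|B_K|$. The expected number of plans of a tight clique that are active but not executed is at most $\beta\,\E_\pi[\dev(u)]=o(\beta\Delta)$.

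These bounds remain valid when evictions are counted with multiplicity. Each quantity in (i)--(iii) is then a sum of independent variables with values in $[0,6]$, one for each plan. By the Chernoff bound, it deviates from its mean by more than $\beta\Delta/\log\Delta$ with probability at most $\exp(-\Delta^{1/4})$.

For (iv), first expose the plans of the other cliques. Let $p_c$ be the $\pi_K$-measure of the holes adjacent to a hole requested with colour $c$. Unless (i) fails at a hole of $K$, we have $\sum_cp_c\le3\beta\Delta$. Now expose the plans of $K$ in order, stopping if more than $3\beta\Delta$ requests have been made, since (i) then fails. Given the past, a plan is active and has a clash with probability at most $\beta\sum_c(p_c+4\beta\Delta/L)$, where $c$ ranges over the colours it owns. These bounds sum to $O(\beta^2\Delta/\rho)=O(\log\Delta)$. So the probability that (iv) fails while (i) holds throughout $K$ is at most $\exp(-\Delta^{1/4})$.

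Each of these bad events depends only on the plans of cliques within bounded distance. The local lemma therefore applies with $d=\Delta^{O(1)}$.
\end{proofclaim}

Fix an outcome as in Claim~\ref{cl:random}. Then (a) and (b) hold. For (c), note that $e_K-z_K$ equals the number of executed pairs of $M_K$ minus the number of evicted vertices of $B_K$. If $K$ is not tight, then this is at least $-\beta\Delta$, and (c) follows from $\sigma_K>4\beta\Delta$.

Suppose that $K$ is tight. Ignoring clashes, each executed plan of $K$ adds exactly $1$ to $a_K+e_K-z_K$. Indeed, a plan without a pair colours one hole and evicts nothing from $B_K$. A plan with a pair that owns $j$ colours will colour $j$ holes, evict $j$ vertices of $B_K$, and contribute one pair. By Claim~\ref{cl:random} and~\eqref{eq:n01},
\begin{align*}
a_K+e_K-z_K&\ge\beta\Big(n_0+\frac{n_1}2-3\theta\Delta-\Big(\frac12-\varepsilon\Big)(n_1+3\alpha\Delta)\Big)-o(\beta\Delta)\\
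&\ge\beta\big(\varepsilon(n_0+n_1)-2\alpha\Delta\big)\ge\varepsilon\beta\Delta/20.\qedhere
\end{align*}
\end{proof}

\subsection{Colouring the Evicted Vertices}

\begin{lemma}\label{lem:groups}
The evicted vertices can be properly coloured with $\ell=o(\Delta)$ new colours so that each group is monochromatic and the following holds. For every crowded clique $K$ and every new colour not used on $K\cup J_K$, the holes with no neighbour of that colour have $\pi_K$-measure at least $\alpha/2$.
\end{lemma}

\begin{proof}
For a group $Z$, let $p_K(Z)$ be the $\pi_K$-measure of the holes with a neighbour in $Z$. If $Z\not\subseteq K\cup J_K$, then $p_K(Z)\le1-\alpha$. For a single vertex this is the definition of $J_K$, and for a pair it follows from~\eqref{eq:sumatt}. We also have $\sum_Zp_K(Z)\le4\beta\Delta$ by Lemma~\ref{lem:evict}(a), and $\sum_Kp_K(Z)\le4$ by~\eqref{eq:sumall}. Call $Z$ \emph{heavy} for $K$ if $p_K(Z)\ge\Delta^{-0.1}$, and \emph{light} otherwise.

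Give each group an independent uniform label from a set of size $\lceil\Delta^{0.6}\rceil$. We require the following for every label.
\begin{itemize}
\item Each group is adjacent to at most $\Delta^{0.1}$ groups with this label.
\item Each $K$ has at most $\Delta^{0.1}$ heavy groups with this label.
\item For each $K$, the sum of $p_K(Z)$ over the light groups with this label is at most $\alpha/2$.
\end{itemize}
The three expectations are $o(1)$, $O(\sqrt{\log\Delta})$ and $o(1)$. By the Chernoff bound, each requirement fails with probability at most $\exp(-\Delta^{0.05})$. Each is independent of all but $\Delta^{O(1)}$ others, so the local lemma gives a labelling that meets them all.

Within each label, join two groups if they are adjacent or are heavy for the same clique. A group is heavy for at most $4\Delta^{0.1}$ cliques, so this graph has maximum degree $O(\Delta^{0.2})$. Colour it greedily, with separate colours for each label. This uses $O(\Delta^{0.8})$ colours. Each colour class contains at most one heavy group for each $K$, and the lemma follows.
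\end{proof}

\subsection{Colouring the Holes}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We show that $k_0+m$ colours suffice, where
$$m=\big\lfloor\tfrac12(\Delta+\omega)-\varepsilon\beta\Delta/25\big\rfloor-k_0=(1-o(1))\theta\Delta.$$
This proves the theorem with $c=\varepsilon\kappa/25$.

Apply Lemmas~\ref{lem:evict} and~\ref{lem:groups}. Now only vertices of $U$ are uncoloured, and $m-\ell$ colours are still unused. We call these colours \emph{fresh}.

First we colour the holes outside the crowded cliques greedily with fresh colours. Those outside crowded cores come first. They have rate $1$, so each is adjacent to at most $2\rho\Delta$ others. Those in crowded cores can then be coloured by Lemma~\ref{lem:isolated}(b).

We treat the crowded cliques one at a time. Let $K$ be the current one, with $h=|K\cap U|$. The definition of $\sigma_K$ gives $h\le m+\varepsilon\beta\Delta/20-\sigma_K$. So Lemma~\ref{lem:evict}(c) gives
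\begin{equation}\label{eq:budget}
h-a_K-e_K+z_K\le m-\sigma_K/2.
\end{equation}

Call a colour \emph{special} if it is the former colour of an evicted good vertex of $K$, or if it is one of the $\ell$ new colours and is not used on $K\cup J_K$. There are at least $e_K+\ell-z_K$ special colours, and at most $o(\Delta)$. For each of them, the holes that do not see it on a vertex outside $U$ have $\pi_K$-measure at least $\alpha/2$.

Discard a special colour if the holes of $K$ that already see it on $U\setminus K$ have measure greater than $\alpha/4$. By Lemma~\ref{lem:isolated}(a), at most $4\sqrt\theta\,\sigma_K/\alpha\le\sigma_K/4$ colours are discarded. Each remaining special colour is available at a set of holes of measure at least $\alpha/4$. Such a set contains at least $\alpha L/4$ holes, of which only $o(\Delta)$ have been coloured. Hence we can give these colours to distinct uncoloured holes of $K$.

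By~\eqref{eq:budget}, at most $m-\ell-\sigma_K/4$ holes of $K$ remain. We colour them greedily with fresh colours, beginning with those that have more than $\sigma_K/4$ neighbours in $U\setminus K$. By Lemma~\ref{lem:isolated}(a), these have measure at most $4\sqrt\theta$. Every hole of $K$ has measure at least $1/(3\theta\Delta)$, so there are at most $12\theta^{3/2}\Delta$ of them. By Lemma~\ref{lem:isolated}(b), each sees at most
$$(1-\varepsilon)\theta\Delta+12\theta^{3/2}\Delta<m-\ell$$
fresh colours when its turn comes. Each later hole sees at most $(m-\ell-\sigma_K/4-1)+\sigma_K/4<m-\ell$ fresh colours. So the colouring extends to $K$, and in the end to all of $G$.
\end{proof}

\section{Reed's Conjecture}\label{sec:reed}

It remains to pass from one value of $\omega/\Delta$ to all larger values. For this we use the following theorem of King.

\begin{theorem}\label{thm:king}\emph{\cite{King}}
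If $\omega(G)>\frac23(\Delta(G)+1)$, then some independent set of $G$ meets every maximum clique.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon\le\frac1{100}$. Let $c$ be given by Theorem~\ref{thm:tech}, and let $t_0$ be large. We fix $t\ge t_0$ and use induction on $\Delta$. Note that $\Delta\ge t$. If $\omega=\lceil(\frac23+\varepsilon)\Delta\rceil$, then Theorem~\ref{thm:tech} gives the result.

Otherwise $\omega-1\ge(\frac23+\varepsilon)(\Delta-1)$. There is a maximal independent set $I$ that meets every clique of size $\omega$. This is trivial if $\omega(G)<\omega$, and follows from Theorem~\ref{thm:king} if $\omega(G)=\omega$. Then $\Delta(G-I)\le\Delta-1$ and $\omega(G-I)\le\omega-1$, and these parameters have the same value of $t$. By induction,
$$\chi(G)\le1+\chi(G-I)\le\tfrac12(\Delta+1+\omega)-c\sqrt{t\log t},$$
as required.
\end{proof}

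\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $t_0$ be given by Theorem~\ref{thm:main}. If $\Delta(G)+1-\omega(G)\ge t_0$, then that theorem applies. Otherwise Theorem~\ref{thm:reed} applies, provided $\Delta_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Kim~\cite{Kim} proved that there are triangle-free graphs on $n$ vertices with independence number $O(\sqrt{n\log n})$. Take one with $n=2t$ and delete vertices one at a time. Each deletion lowers the difference between the order and the independence number by at most $1$. So we reach a triangle-free graph $F$ with $t+a$ vertices and independence number $a$, where $a=O(\sqrt{t\log t})$.

Let $G$ be the join of the complement of $F$ with a clique on $\Delta+1-t-a$ vertices. Then $G$ has maximum degree $\Delta$ and clique number $\omega=\Delta+1-t$. Each colour class contains at most two vertices of $F$, so
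$$\chi(G)\ge\Delta+1-\tfrac12(t+a)=\tfrac12(\Delta+1+\omega)-\tfrac12a,$$
as required.
\end{proof}

\end{document}
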